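# On the dimensions of representations attached to a conjugacy class

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a simply connected almost simple algebraic group over $\mathbb C$. Let $\ell>1$ be an odd integer, prime to $3$ if $G$ has type $G_2$, and let $\epsilon$ be a primitive $\ell$-th root of $1$. Let $\mathbf U_\epsilon$ be the simply connected quantum group of De Concini and Kac.

De Concini, Kac and Procesi attached to each conjugacy class $C$ of $G$ a quotient $\mathbf U_C$ of $\mathbf U_\epsilon$ of dimension $\ell^{\dim G}$, well defined up to isomorphism (see 1.2). Every simple $\mathbf U_\epsilon$-module factors through such a quotient. In [DKP1, 6.8] they conjectured:

(a) *The dimension of any finite dimensional $\mathbf U_C$-module is divisible by $\ell^{\dim C/2}$.*

In this paper we determine exactly when (a) is true, and we show that the bound is attained. We say that $\ell$ is *good* if it has no prime factor which is bad for $G$. Thus $\ell$ is good unless $3\mid\ell$ and $G$ has type $F_4,E_6,E_7,E_8$, or $5\mid\ell$ and $G$ has type $E_8$.

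**Theorem 0.2.** *(a) There is a product $c$ of bad primes, depending only on $G$, such that $\ell^{\dim C/2}$ divides $c\dim V$ for all $\ell$, all $C$ and all finite dimensional $\mathbf U_C$-modules $V$. In particular, 0.1(a) holds when $\ell$ is good.*

*(b) If $\ell$ is good and prime to the order of the centre of $G$, then for every $C$ there is a simple $\mathbf U_C$-module of dimension exactly $\ell^{\dim C/2}$.*

*(c) If a bad prime $p$ divides $\ell$, then for some $C$ there is a $\mathbf U_C$-module of dimension $\ell^{\dim C/2}/p$.*

Thus the conjecture holds for $(G,\ell)$ if and only if $\ell$ is good. For example, if $5\mid\ell$, the unipotent class $A_4+A_3$ of $E_8$ has dimension $200$ and carries a module of dimension $\ell^{100}/5$.

**0.3.** Statement 0.1(a) was proved for regular classes in [DKP2], in type $A$ for prime $\ell$ in [Ca], and for spherical classes and good $\ell$ in [CCC]; see also the preprint [K]. The closest earlier result is due to Sevostyanov [S]. He proves 0.1(a) for an arbitrary class under additional arithmetic conditions on $\ell$, which depend on an element of the Weyl group attached to $C$. Our proof of 0.2(a) is independent of his.

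The question answered in 0.2(b) was posed by Carnovale and Simion [CS], who observed that a condition involving the centre is necessary. It is the quantum analogue of Humphreys' conjecture, proved by Premet and Topley [PT]. To our knowledge, 0.2(b), 0.2(c) and the full range of $\ell$ in 0.2(a) are new. We do not treat even $\ell$, and for bad $\ell$ we do not find the smallest dimension for each class.

**0.4.** Our starting point is Lusztig's partition of $G$ into strata indexed by the $2$-special representations of the Weyl group [L2]. We attach a stratum to certain simple highest weight modules of the generic quantum group. When such a module is specialized at $\epsilon$, it gives modules over algebras $\mathbf U_C$. The class $C$ can change with $\epsilon$, but its stratum cannot (Theorem 4.3). Part (b) comes from cases where the centralizer does not change. Part (c) comes from strata which contain both an isolated semisimple class and a unipotent class.

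In §2 we prove (a) by reduction modulo the primes dividing $\ell$. Reduction modulo $p$ was used for prime $\ell$ in [Ca], and our count over $p$-th powers is in the spirit of [PS]. In §3 we construct highest weight modules using a formal splitting theorem of Losev. In §4 we specialize them and prove (b). That section follows the pattern of Premet's reduction of primitive ideals modulo $p$ in [P2]. In §5 we prove (c).

**0.5.** *Notation.* We fix a maximal torus $T$ and a Borel subgroup $B=TN$. Let $G^0=N^-TN$ be the big cell. Gothic letters denote Lie algebras. Let $R,R^+,Q,P,W,\rho$ be the roots, positive roots, root lattice, weight lattice, Weyl group and half sum of positive roots. We write $\operatorname{ht}\lambda=\langle\lambda,\check\rho\rangle$. The invariant form $(\,,)$ gives short roots square length $2$.

For $s\in T$, the symbols $R_s,W_s,\rho_s$ refer to the connected group $Z_G(s)$. For any $R'\subset R$, the torsion of $Q/\mathbb ZR'$ involves only bad primes. The same is true for coroots.

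Let $M$ be a sum of finite dimensional simple modules over $G$ or over the generic quantum group. We write $M^{\le n}$ for the sum of those whose highest weight has height $\le n$.

## 1. Preliminaries

**1.1.** In §1 and §2 we allow $G$ to be the derived group of a Levi subgroup of the group in 0.1.

Let $\mathbf U$ be the quantum group with generators $E_i,F_i,K_\lambda$ ($\lambda\in P$), with the conventions of [Ja]. It is graded by $Q$, and
$$\operatorname{ad}E_i(x)=K_i[K_i^{-1}E_i,x],\qquad \operatorname{ad}F_i(x)=[F_i,x]K_i .$$
For $\alpha\in R^+$ let $E_\alpha,F_\alpha$ be the root vectors defined by the braid group action. Set $q_\alpha=q^{(\alpha,\alpha)/2}$, $x_\alpha=(q_\alpha-q_\alpha^{-1})E_\alpha$, $y_\alpha=(q_\alpha-q_\alpha^{-1})F_\alpha$. Then
$$[x_\alpha,y_\alpha]=(q_\alpha-q_\alpha^{-1})(K_\alpha-K_{-\alpha}).\tag a$$

Let $\mathcal A=\mathbb Z[q,q^{-1}]$. The ordered monomials in $x_\alpha,K_\lambda,y_\alpha$ form a basis of an $\mathcal A$-algebra $\mathbf U_{\mathcal A}$. Those in $x_\alpha,K_{2\lambda},y_\alpha K_\alpha$ form a basis of a subalgebra $\mathbf V_{\mathcal A}$. This subalgebra is stable under the adjoint action of Lusztig's divided power form $\dot{\mathbf U}_{\mathcal A}$. See [DP, §12] and [HL, §5]. A change of subscript denotes a change of scalars.

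**1.2.** We recall some facts from [DKP1] and [DP]; here $\ell=1$ is allowed. The elements $x_\alpha^\ell$, $K_{2\ell\lambda}$, $(y_\alpha K_\alpha)^\ell$ generate a central subalgebra $Z$ of $\mathbf V_\epsilon$, over which $\mathbf V_\epsilon$ is free of rank $\ell^{\dim G}$.

(a) *There is an isomorphism $Z\cong\mathbb C[G^0]$ under which $K_{-2\ell\lambda}$ is the character $\lambda$ of $T$, and $\pm x_\alpha^\ell$, $\pm(y_\alpha K_\alpha)^\ell$ are Chevalley coordinates on $N^-$, $N$. The adjoint action on $Z$ factors through the quantum Frobenius map and is the conjugation action of $\mathfrak g$.*

This normalization is the one given by the invariant form of [Ja, 6.20], which identifies $Z$ with functionals on $\dot{\mathbf U}_\epsilon$ factoring through the Frobenius map. The resulting conjugacy classes agree with those of [DKP1] up to inversion. This does not affect 0.2.

For $g\in G^0$ let $\mathbf U_g$ be the fibre of $\mathbf V_\epsilon$ at $g$. Since $\ell$ is odd, it is also the fibre of $\mathbf U_\epsilon$ at any point of its $\ell$-centre above $g$. By [DKP1, §6], its isomorphism class depends only on the conjugacy class $C$ of $g$. This is $\mathbf U_C$.

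**1.3.** Let $m\ge1$ and $v_0^m=\epsilon$. Let $\mathcal R=\mathbb C[[v-v_0]]$, with $q=v^m$, and let $\mathcal K$ be its quotient field. Let $\mathbf V^f_{\mathcal K}$ be the ad-locally finite part of $\mathbf V_{\mathcal K}$. The image $\mathbf V^f_\epsilon$ of $\mathbf V_{\mathcal R}\cap\mathbf V^f_{\mathcal K}$ is an ad-stable subalgebra of $\mathbf V_\epsilon$.

By [JL] it contains $K_{-2\lambda}$ for dominant $\lambda$. Hence it contains $E_iK_{-2\omega_i}$ and $F_iK_iK_{-2\omega_i}$, where the $\omega_i$ are the fundamental weights. Therefore:

(a) *For $x\in\mathbf V_\epsilon$ we have $xK_{-2\ell j\rho}\in\mathbf V^f_\epsilon$ for $j\gg0$.*

We show:

(b) *There is a constant $c_0$ such that, for all $n$, every element of $\mathbb C[G]^{\le n}\subset Z$ lifts to $\mathbf V_{\mathcal R}\cap(\mathbf V^f_{\mathcal K})^{\le\ell n+c_0}$.*

For dominant $\lambda$, the function $K_{-2\ell\lambda}$ generates under $\mathfrak g$ all matrix coefficients of the representation of highest weight $\lambda$. Hence $\mathbb C[G]\subset\mathbf V^f_\epsilon$.

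Let $V\subset\mathbb C[G]$ be simple of highest weight $\nu$. Then $V\subset M_\epsilon$ for a saturated ad-stable submodule $M\subset\mathbf V_{\mathcal R}$ of finite rank. Let $\Delta(\lambda)$ denote a Weyl module over $\mathcal R$, and set
$$\Delta'=\Delta(\ell\nu)\otimes\Delta((\ell-1)\rho)\otimes\Delta((\ell-1)\rho)^*.$$
Then $\Delta'_\epsilon$ maps onto $V$. It is projective among finite dimensional modules of type $1$, because the Steinberg module is projective [APW]. So $\operatorname{Ext}^1(\Delta'_\epsilon,M_\epsilon)=0$, and the map $\Delta'_\epsilon\to M_\epsilon$ lifts order by order to $\Delta'\to M$. This gives (b) with $c_0=2(\ell-1)\operatorname{ht}\rho$.

**1.4.** We use the reduction theorem of De Concini and Kac [DK]; see also [CS]. Let $g\in C$ have semisimple part $s$. Let $L$ be the smallest Levi subgroup containing $Z_G(s)$, with centre $Z_L$.

(a) *Every simple $\mathbf U_C$-module has dimension $\ell^{(\dim G-\dim L)/2}\dim V'$, where $V'$ is a module over the analogous algebra for $[L,L]$ and the class of an element of $[L,L]\cap gZ_L$.*

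**1.5.** Let $M$ be a $Q$-graded vector space such that $\operatorname{ch}M\cdot\prod_{\alpha\in R^+}(1-e^{-\alpha})$ is a nonzero finite sum. Let $p_M\in S(\mathfrak t^*)$ be the lowest nonzero term of the Taylor expansion of this sum.

For $s\in T$ and an irreducible closed $T$-stable subvariety $Y\subset sN$, set $p_Y=p_{\mathbb C[Y]}$. This is the equivariant class of $Y$. It has degree $\operatorname{codim}Y$ and is positive on the open dominant chamber.

Let $H=Z_G(s)$ and $N_H=N\cap H$. Conjugation gives a $T$-equivariant isomorphism
$$N\times^{N_H}sN_H\cong sN.\tag a$$
Let $O$ be a nilpotent orbit of $H$, and let $C$ be the class containing $s\exp O$. By (a), the components $Y$ of $\overline{C\cap sN}$ correspond to the orbital varieties of $O$. They have dimension $\dim C/2$, and $p_Y$ is the Joseph polynomial of the orbital variety.

By [J1] and [H], these polynomials span the Springer representation $E_O$ of $W_s$. Distinct orbits give non-isomorphic representations. The $W$-module generated by $E_O$ is irreducible [LS, 3.2]. It is the $2$-special representation which labels the stratum of $C$ in [L2, §2].

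Let $L(\mu)$ be the simple $\mathfrak h$-module of highest weight $\mu$. The associated variety of its annihilator is the closure of one orbit $O$. The polynomial $p_{L(\mu)}$, formed with $R_s^+$, lies in $E_O$ ([J1], [J2]).

**1.6.** Let $X$ be an irreducible affine $G$-scheme of finite type with finitely many orbits. The graded algebra associated with the filtration $\mathbb C[X]^{\le n}$ is finitely generated of dimension $\dim X$ [Po]. Hence
$$\dim\mathbb C[X]^{\le n}\sim\gamma(X)\,n^{\dim X},\qquad \gamma(X)>0.$$
If $X$ is generically reduced, then $\gamma(X)=\gamma(X_{\rm red})$. Indeed, the nilradical is a quotient of $V\otimes\mathbb C[X']$ with $V$ finite dimensional and $\dim X'<\dim X$.

## 2. Divisibility

**2.1.** By 1.4(a), it is enough to prove 0.2(a) for the class $C$ of an element $su$ such that $H=Z_G(s)$ is semisimple. There are finitely many such classes, and $s$ has finite order. Put $\dim C=2d$.

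Let $\delta$ be the dimension of a simple $\mathbf U_C$-module. We may compute $\mathbf U_C$ at a general point of $C$. So $\mathbf V_\epsilon\otimes_Z\mathbb C(C)$ has a simple quotient of dimension $\delta^2$ over its centre. Let $n$ be the degree of that centre over $\mathbb C(C)$.

Let $A=\mathbf V_\epsilon/\mathfrak P$ be the image of $\mathbf V_\epsilon$ in this quotient. It is torsion free of rank $n\delta^2$ over $\mathbb C[\bar C\cap G^0]$. We show:

(a) *Every prime factor of $n$ is bad.*

The prime ideal $\mathfrak P$ is minimal over the ideal generated by the equations of $\bar C\cap G^0$. Hence it is $Q$-graded. On $\mathbf V_\epsilon$ we have
$$\operatorname{ad}F_i^{(\ell)}(x)=D_i(x)+\sum_{j=0}^{\ell}c_jF_i^jxF_i^{\ell-j}K_i^\ell .$$
Here the $c_j$ are scalars, and $D_i$ is the derivation obtained by specializing $[F_i^{(\ell)},x]K_i^\ell$. The sum preserves graded ideals. It vanishes for $x=1$, hence for central $x$.

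In characteristic zero, a derivation which preserves an ideal of a noetherian algebra preserves the minimal primes over it. So $\mathfrak P$ is stable under $D_i$ and $\operatorname{ad}F_i^{(\ell)}$. The same argument, with $K_i^{-1}E_i$ in place of $F_i$, applies to $\operatorname{ad}E_i^{(\ell)}$.

The centre $Z(A)$ commutes with all $K_{2\lambda}$, so its weights lie in $\ell Q$. The operators just considered act on $Z(A)$ as derivations. Derivations extend uniquely to algebraic field extensions, so these operators define an action of $\mathfrak g$ extending that on $\mathbb C[\bar C]$.

By 1.3(a), the locally finite part of $Z(A)$ has the same quotient field as $Z(A)$. It is a rational module over the adjoint group. Hence this field is the function field of a homogeneous covering of $C$ for the adjoint group. Thus $n$ divides the number of components of $Z_H(u)/Z_G$.

That number involves only bad primes. This is true of $Z_H/Z_G$ by 0.5, and it is known for the component groups of unipotent centralizers in the adjoint group of $H$. This proves (a).

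**2.2.** Write $\ell=p^a\ell'$ with $p$ prime, $a\ge1$ and $p\nmid\ell'$. The ideal $\mathfrak P$ is defined over a number field. Let $\mathcal O$ be the local ring of a large number field at a prime above $p$, with uniformizer $\varpi$ and residue field $k$.

Let $Z_{\mathcal O}\subset\mathbf V_{\mathcal O}$ be generated by the elements in 1.2. By 1.2(a), its spectrum is the big cell of the Chevalley group over $\mathcal O$. Let $\mathcal X$ be the closure of $C\cap G^0$ in this big cell.

The special fibre $\mathcal X_k$ is nonempty, since $C$ meets $B(\mathcal O)$. By flatness it has pure dimension $2d$. Let $\eta$ be a generic point of $\mathcal X_k$, and let $\kappa$ be the length of $\mathcal O_{\mathcal X,\eta}/\varpi$. We show:

(a) *$p^{2ad}$ divides $\kappa n\delta^2$.*

Let $A_\eta$ be the localization at $\eta$ of the image of $\mathbf V_{\mathcal O}$ in $A$. It is finitely generated and torsion free of rank $n\delta^2$ over the one-dimensional local domain $\mathcal O_{\mathcal X,\eta}$. Hence $A_\eta/\varpi$ has length $\kappa n\delta^2$.

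Modulo $\varpi$, the number $\epsilon$ is congruent to a primitive $\ell'$-th root of $1$. By 1.2 applied to $\ell'$, the elements $x_\alpha^{\ell'}$, $K_{2\ell'\lambda}$, $(y_\alpha K_\alpha)^{\ell'}$ generate a central subalgebra $Z'$ of $\mathbf V_k$. The algebra $Z_k$ consists exactly of the $p^a$-th powers in $Z'$.

So there is a unique point of $\operatorname{Spec}Z'$ above $\eta$. Its residue field is $k(\eta)^{1/p^a}$, which has degree $p^{2ad}$ over $k(\eta)$. Since $A_\eta/\varpi$ is a $Z'$-module, its length is divisible by this degree. This proves (a).

**2.3.** We show:

(a) *If $p$ is good, then $\kappa=1$.*

The numbers $\alpha(s)$ have order prime to $p$. Hence $\alpha(s)-1$ is a unit in $\mathcal O$ for $\alpha\notin R_s$. Thus $H$ extends to a reductive group over $\mathcal O$, it is the centralizer of $s$ in both fibres, and 1.5(a) holds over $\mathcal O$.

The weighted Dynkin diagram of $u$ defines a grading $\mathfrak h=\bigoplus\mathfrak h_i$ over $\mathcal O$. It also defines subgroups $\Pi\supset N_2$ of $H$ with Lie algebras $\mathfrak h_{\ge0}$, $\mathfrak h_{\ge2}$. Consider
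$$\phi:G\times^\Pi sN_2\to G,\qquad (g,x)\mapsto gxg^{-1}.$$
The source is smooth over $\mathcal O$ with irreducible fibres. The map $G\times^{B\cap H}sN_H=G\times^BsN\to G$ is proper, so $\phi$ is proper. It is therefore enough to show that $\phi$ is birational onto its image in both geometric fibres. The cycle $\mathcal X_k$ is then the direct image of the special fibre of the source, restricted to the big cell, and it has multiplicity one.

The prime $p$ is good for $H$ and does not divide $|\pi_1(H)|$. We use the following facts of Dynkin–Kostant theory in good characteristic (see [P1], transported by a Springer isomorphism; factors $SL_n$ are treated inside $GL_n$). A general $u\in N_2$ has dense $\Pi$-orbit, and $Z_H(u)\subset\Pi$. If $e\in\mathfrak h_2$ is its leading term, then $\operatorname{ad}e$ is injective on $\mathfrak h_i$ for $i<0$.

The first two facts show that $\phi$ is generically injective. To see that it is generically unramified, let $y\in\mathfrak g$ satisfy $(\operatorname{Ad}(su)^{-1}-1)y\in\mathfrak h_{\ge2}$. The operator is invertible on $\mathfrak g/\mathfrak h$, so $y\in\mathfrak h$. The third fact, applied to the lowest component of $y$, gives $y\in\mathfrak h_{\ge0}$. This proves (a).

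**2.4.** If $p$ is good, 2.1–2.3 show that $p^{ad}$ divides $\delta$.

If $p$ is bad, then $n$ and $\kappa$ are bounded independently of $\ell$. Indeed, only finitely many classes occur, $n$ divides the order of a fixed group, and $\kappa$ is unchanged when $\mathcal O$ is enlarged. So 2.2(a) gives $p^{ad}\mid p^b\delta$, with $b$ depending only on $G$. This proves Theorem 0.2(a).

## 3. Highest weight modules for generic $q$

**3.1.** Let $t\in T$, $s=t^{-2}$ and $H=Z_G(s)$. Let $\mu\in\mathbb Q\otimes P$, and let $L=L(\mu)$ be the simple $\mathfrak h$-module of highest weight $\mu$. Let $I$ be its annihilator, with associated variety $\bar O$. We set
$$X=G\times^H\operatorname{Spec}(S(\mathfrak h)/\operatorname{gr}I),\qquad \dim X=2d .$$
Thus $X_{\rm red}$ is isomorphic to the closure of the class containing $s\exp O$.

Choose $m$ such that $m(\mu+\rho_s-\rho,P)\subset\mathbb Z$, and write $q=v^m$. Let $\mathbf L$ be the simple highest weight module over $\mathbf U_{\mathbb C(v)}$ with highest weight
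$$K_\lambda\mapsto\lambda(t)\,q^{(\mu+\rho_s-\rho,\lambda)}.\tag a$$
We grade all highest weight modules by $Q$, with the highest vector in degree $0$.

**Proposition 3.2.** *(a) We have $\operatorname{ch}\mathbf L=\operatorname{ch}L\cdot\prod_{\alpha\in R^+-R_s}(1-e^{-\alpha})^{-1}$. In particular $p_{\mathbf L}=p_L$.*

*(b) For any dominant $\nu$, the multiplicity of the simple module of highest weight $\nu$ in the image of $\mathbf V^f_{\mathbb C(v)}$ in $\operatorname{End}\mathbf L$ is at most its multiplicity in $\mathbb C[X]$.*

Part (a) is well known for $s=1$. Modules of this kind with $L$ finite dimensional occur in the work of Mudrov [M]. The proof occupies the rest of this section. In it we extend scalars by $v=e^{\hbar/m}$.

**3.3.** The algebra $\mathbf U_{\mathbb C[[\hbar]]}$ is commutative modulo $\hbar$. Let $\hat{\mathbf U}$ be its completion at the maximal ideal generated by $\hbar$, $x_\alpha$, $y_\alpha$, $K_\lambda-\lambda(t)$. By 1.2(a) with $\ell=1$, this is a flat deformation of $\hat{\mathcal O}_{G,s}$.

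We set $\{a,b\}=\hbar^{-1}[a,b]$ and $h_\lambda=\log(K_\lambda/\lambda(t))$. For $x$ of weight $\beta$ we have $\{h_\lambda,x\}=(\lambda,\beta)x$.

By 1.1(a), the constant term of $\{x_\alpha,y_\alpha\}$ is nonzero exactly when $\alpha\notin R_s$. All other brackets of generators have constant term zero. We apply the torus-equivariant quantum version of Weinstein's splitting theorem [Lo, §2]. It gives
$$\hat{\mathbf U}=\mathbf D\,\hat\otimes_{\mathbb C[[\hbar]]}\,\mathbf S .$$
Here $\mathbf D$ is the completed Weyl algebra on elements $\xi_\alpha,\eta_\alpha$ ($\alpha\in R^+-R_s$) of weights $-\alpha,\alpha$, with $\{\eta_\alpha,\xi_\alpha\}=1$. The algebra $\mathbf S$ is the centralizer of $\mathbf D$. It is a flat deformation of a power series ring whose bracket vanishes at the closed point.

**3.4.** Let $\mathfrak m$ be the maximal ideal of $\mathbf S$. The Lie algebra $\mathfrak m/(\mathfrak m^2+\mathbb C\hbar)$ is spanned by the classes of the $h_\lambda$ and of $x_\alpha,y_\alpha$ for $\alpha\in R_s^+$. By 1.1(a), each pair $x_\alpha,y_\alpha$ generates a copy of $\mathfrak{sl}_2$. So the radical contains no root vector, and is central. This Lie algebra is therefore reductive with root system $R_s$, and we identify it $T$-equivariantly with $\mathfrak h$.

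The Lie algebra $\mathfrak m$ is an inverse limit of successive finite dimensional abelian extensions of $\mathfrak h$. By Whitehead's lemma, $[\mathfrak h,\mathfrak h]$ lifts to $\mathfrak m$. The lift can be taken $T$-equivariant, since $T$ has a fixed point on the affine space of lifts at each step.

Subtracting from $h_\lambda$ a suitable linear combination of the $\xi_\alpha\eta_\alpha$ gives an element $\tilde h_\lambda\in\mathbf S$. If $\lambda$ is orthogonal to $R_s$, this element is central. We lift the centre of $\mathfrak h$ by $\lambda\mapsto\tilde h_\lambda-\hbar(\rho_s-\rho,\lambda)$.

We obtain a homomorphism from the completed Rees algebra of $U(\mathfrak h)$ to $\mathbf S$. It is an isomorphism modulo $\hbar$, hence an isomorphism. Under it, $\tilde h_\lambda$ differs from the element $\lambda\in\mathfrak t\subset\mathfrak h$ by a central element of $\mathfrak m$.

**3.5.** Let $L'$ be any highest weight $\mathfrak h$-module, of highest weight $\mu'\in\mathfrak t^*$. Set
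$$M(L')=\bigoplus_{\beta}(\mathbb C[\xi]\otimes L')_\beta[[\hbar]].$$
Let $\xi_\alpha$ act by multiplication, $\eta_\alpha$ by $\hbar\,\partial/\partial\xi_\alpha$, and $y\in\mathfrak h$ by $\hbar y$.

In a monomial of fixed weight, the number of factors $\xi_\alpha$ is bounded linearly in terms of the number of other factors. Each other factor contributes a power of $\hbar$. Hence the homogeneous elements of $\hat{\mathbf U}$ act continuously on $M(L')$. In particular $\mathbf U_{\mathbb C[[\hbar]]}$ acts.

The weight spaces of $M(L')[\hbar^{-1}]$ are finite dimensional. By density, any graded $\mathbf U$-submodule is stable under $\xi_\alpha,\eta_\alpha$ and $\mathfrak h$. So $M(L')[\hbar^{-1}]$ is a highest weight $\mathbf U$-module, and it is simple if $L'$ is simple.

Its highest weight has the form
$$\Lambda(K_\lambda)=\lambda(t)q^{(\mu'+z(\mu'),\lambda)},$$
where $z(\mu')\in\mathfrak t^*[[\hbar]]$ has coefficients polynomial in $\mu'$. We show:

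(a) $z(\mu')=\rho_s-\rho$.

The components orthogonal to $R_s$ agree, by our choice in 3.4. Let $\alpha\in R_s^+$ and suppose that $\langle\mu'+\rho_s,\check\alpha\rangle=j$ is a positive integer. Take for $L'$ the Verma module. Then $L'$, and hence $M(L')$, has a singular vector of degree $-j\alpha$.

The quantum Casimir operator [L1, 6.1] shows that a singular vector of degree $-\beta$ can exist only if $\Lambda(K_{2\beta})=q^{(\beta,\beta-2\rho)}$. Since $\alpha(t)^2=1$, this gives $\langle\mu'+z(\mu')+\rho,\check\alpha\rangle=j$. Thus $\langle z(\mu')+\rho-\rho_s,\check\alpha\rangle$ vanishes on infinitely many hyperplanes, hence identically. This proves (a).

Taking $L'=L$, we obtain 3.2(a).

**3.6.** We prove 3.2(b). Let $\hat A$ be the quotient of $\hat{\mathbf U}$ by the closed ideal generated by the Rees ideal of $I$. It is complete and has no $\hbar$-torsion. The formulas in 1.1 show that the adjoint action extends to $\hat A$. The action of $\mathbf U_{\mathbb C[[\hbar]]}$ on $M(L)$ factors through its image in $\hat A$.

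Let $V$ be the simple $G$-module of highest weight $\nu$, and let $V_\hbar$ be its deformation. The reduction of $\operatorname{Hom}(V_\hbar,\hat A)$ modulo $\hbar$ injects into $\operatorname{Hom}_{\mathfrak g}(V,\hat A/\hbar)$. So the multiplicity in question is at most the dimension of the latter space.

Now $\hat A/\hbar$ is a quotient of $\hat{\mathcal O}_{G,s}$ by a $\mathfrak g$-stable ideal. The conjugation map $G\times^HH\to G$ is étale at $(1,s)$. Hence $\hat A/\hbar$ is coinduced from an $\mathfrak h$-equivariant quotient $S'$ of $\hat{\mathcal O}_{H,s}$. This gives
$$\operatorname{Hom}_{\mathfrak g}(V,\hat A/\hbar)=\operatorname{Hom}_{\mathfrak h}(V,S'),\qquad \hat A/\hbar\cong\hat S((\mathfrak g/\mathfrak h)^*)\,\hat\otimes\,S',$$
where the second isomorphism is one of local rings with $T$-action.

Compare this with the splitting in 3.3, and pass to associated graded rings. We find that $\operatorname{gr}S'$ and $S(\mathfrak h)/\operatorname{gr}I$ have the same $T$-character in each degree. They are therefore isomorphic as $H$-modules. Frobenius reciprocity gives 3.2(b).

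## 4. Specialization and strata

**4.1.** We keep the setup of 3.1 and choose $v_0$ with $v_0^m=\epsilon$. Let $\mathcal R$ be as in 1.3. The highest vector of $\mathbf L$ generates a $\mathbf V_{\mathcal R}$-lattice whose weight spaces are free of finite rank. Its reduction $\mathbf L_\epsilon$ has the same character as $\mathbf L$.

On $\mathbf L_\epsilon$ we have $x_\alpha^\ell=0$, and $K_{-2\ell\lambda}$ acts as $\lambda(s')$ for some $s'\in T$. Thus $\mathbf L_\epsilon$ is a coherent sheaf on $s'N$. If $v_0^\ell=1$, then $s'=s^\ell$.

Let $A$ now be the image of $\mathbf V_{\mathcal R}$ in $\operatorname{End}\mathbf L_{\mathcal K}$. Its reduction $A_\epsilon$ is a quotient of $\mathbf V_\epsilon$ by an ad-stable ideal. So its support in $G^0$ is a union of sets $C\cap G^0$. This support contains the support of $\mathbf L_\epsilon$.

**4.2.** Let $C$ be a class which meets the support of $A_\epsilon$. Let $a_C\ge1$ be the dimension of $A_\epsilon\otimes_Z\mathbb C(C)$. We show:

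(a) *We have $\dim C\le2d$. If equality holds, then $a_C\,\gamma(\bar C)\le\ell^{2d}\gamma(X)$.*

By 1.3(a), there are elements $b_1,\dots,b_{a_C}$ of $\mathbf V_{\mathcal R}\cap\mathbf V^f_{\mathcal K}$ which map to a basis of $A_\epsilon\otimes_Z\mathbb C(C)$. Lift a basis of $\mathbb C[\bar C]^{\le n}$ to $\mathbb C[G]^{\le n}$, and then to elements $z_i$ as in 1.3(b).

The products $z_ib_j$ lie in $(\mathbf V^f_{\mathcal K})^{\le\ell n+c_1}$, with $c_1$ independent of $n$. Their images in $A_\epsilon$ are linearly independent. Since $A$ is torsion free, their images in $\operatorname{End}\mathbf L_{\mathcal K}$ are linearly independent. By 3.2(b),
$$a_C\dim\mathbb C[\bar C]^{\le n}\le\dim\mathbb C[X]^{\le\ell n+c_1}.$$
Letting $n$ tend to infinity and using 1.6, we obtain (a).

**Theorem 4.3.** *The support of $\mathbf L_\epsilon$ has dimension $d$. For each component $Y$ of dimension $d$, let $r_Y$ be the generic length of $\mathbf L_\epsilon$ along $Y$, and let $C_Y$ be the class of a general point of $Y$.*

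*(a) We have $\sum_Yr_Y\,p_Y=\ell^d\,p_L$.*

*(b) Each $C_Y$ has dimension $2d$ and lies in the stratum of $s\exp O$.*

*(c) There is a $\mathbf U_{C_Y}$-module of dimension $r_Y$.*

The coordinates on $s'N$ act on $\mathbf L_\epsilon$ in degrees $-\ell\alpha$. Suppose that the support has dimension $d'$. Then the leading term of $\operatorname{ch}\mathbf L_\epsilon$ is
$$\ell^{-d'}\sum_{\dim Y=d'}r_Y\,p_Y\Big/\prod_{\alpha\in R^+}\alpha .$$
There is no cancellation, by the positivity in 1.5. By 3.2(a), the same term equals $p_L/\prod_{\alpha\in R^+}\alpha$, which has degree $-d$. Hence $d'=d$ and (a) holds.

Only finitely many classes meet $s'N$, so $C_Y$ is defined. By 1.5 we have $\dim C_Y\ge2d$, and 4.2(a) gives equality. So $Y$ is a component of $\overline{C_Y\cap s'N}$, and $p_Y$ lies in the representation labelling the stratum of $C_Y$.

Group the terms of (a) according to strata. Each partial sum is nonzero by positivity. Different partial sums lie in non-isomorphic irreducible $W$-modules. Since $p_L\in E_O$, only the stratum of $s\exp O$ occurs. This proves (b).

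For (c), filter $\mathbf L_\epsilon$ by the powers of the ideal of $Y$ in $Z$. Then take the direct sum of the fibres of the successive quotients at a general point of $Y$.

**4.4.** We now assume that $\ell$ is good and prime to $|P/Q|$. By 0.5:

(a) *For any $R'\subset R$, the torsion of $P/\mathbb ZR'$ has order prime to $\ell$.*

Let $C$ be the class containing $s_0\exp O$, where $s_0\in T$ and $O$ is a nilpotent orbit of $H=Z_G(s_0)$. Put $\dim C=2d$. By 0.2(a), it is enough to find a nonzero $\mathbf U_C$-module of dimension at most $\ell^d$.

We may assume that $O$ is rigid. Indeed, suppose that $O$ is induced from a rigid orbit $O'$ of a Levi subgroup $M$ of $H$. For general $z\in Z_M^0$, the element $s_0z$ has centralizer $M$. By [LS], the classes containing $s_0z\exp O'$ have dimension $2d$, and $C$ lies in the closure of their union.

On the other hand, the set of $g\in G^0$ such that $\mathbf U_g$ has a module of dimension $j=\ell^d$ is closed. It is the image of the projective scheme over $G^0$ of $j$-dimensional quotient modules of $\mathbf U_g^{\oplus j}$. This justifies the reduction.

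**4.5.** By Premet's theorem [P3], every nilpotent orbit closure is the associated variety of a primitive ideal of multiplicity one. Choose such an ideal $I\subset U(\mathfrak h)$ for $\bar O$. Thus $S(\mathfrak h)/\operatorname{gr}I$ is generically reduced. By Duflo's theorem, $I$ is the annihilator of some $L(\mu)$.

The integral root system $R_\mu\subset R_s$ has the same rank as $R_s$. Otherwise $E_O$ would be obtained by truncated induction from the Springer representation of an orbit in a proper Levi subalgebra. Then $O$ would be induced, by [LS].

We have $(\mu,\alpha)\in\mathbb Z$ for $\alpha\in R_\mu$. By 4.4(a), after twisting $L(\mu)$ by a character of $\mathfrak h$, we may assume that $\mu$ is rational and that the integer $m$ in 3.1 is prime to $\ell$. We can then choose $v_0$ with $v_0^\ell=1$.

By 4.4(a) again, there is $s\in Z_H$ with $s^\ell=s_0$. Then $Z_G(s)=H$. Choose $t\in T$ with $t^{-2}=s$ and apply 4.1. We have $s'=s_0$.

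We repeat the proof of 4.3(b) with $W_s$ in place of $W$, grouping the terms by nilpotent orbits of $H$. It shows that $C_Y=C$ for every $Y$. Hence $C$ meets the support of $A_\epsilon$.

Finally, $X$ is generically reduced and $X_{\rm red}=G\times^H\bar O\cong\bar C$. So $\gamma(X)=\gamma(\bar C)$, and 4.2(a) gives $a_C\le\ell^{2d}$. Thus $\mathbf U_C$ has a nonzero quotient algebra of dimension at most $\ell^{2d}$. A simple module over that quotient has dimension at most $\ell^d$. This proves Theorem 0.2(b).

## 5. Counterexamples

**5.1.** Let $(G,p)$ be one of $(F_4,3)$, $(E_6,3)$, $(E_8,5)$, and assume that $p\mid\ell$. In these cases $\check\rho$ is a cocharacter of $T$. Let $s=\check\rho(\zeta)$, where $\zeta$ has order $p$. Then $R_s$ consists of the roots whose height is divisible by $p$.

In 3.1 we take $\mu=0$, $m=2$, and $t$ of order $p$. We choose $v_0$ with $v_0^\ell=1$. Then $s'=1$, $d=|R^+|-|R_s^+|$, and 4.3(a) becomes
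$$\sum_Yr_Y\,p_Y=\ell^d\prod_{\alpha\in R_s^+}\alpha.\tag a$$
We identify $N$ with $\mathfrak n$. Each $Y$ is an orbital variety for a nilpotent orbit of dimension $2d$.

There is a unique simple root with coefficient $p$ in the highest root. Let $\check\omega$ be the corresponding fundamental coweight. It gives a grading $\mathfrak n=\bigoplus_{j=0}^p\mathfrak n_j$. Let $e\in\mathfrak n_0$ be regular nilpotent in the Levi subalgebra centralizing $\check\omega$.

For $j\ge1$, let $n_j$ be the number of Jordan blocks of $\operatorname{ad}e$ on $\mathfrak n_j$. Let $n'_j$ be the number of roots of $R_s^+$ occurring in $\mathfrak n_j$. No root of $R_s$ occurs in $\mathfrak n_0$, since the heights there are less than $p$.

The modules $\mathfrak n_1,\dots,\mathfrak n_p$ over the Levi subalgebra are:

- $2\otimes6,\ 6,\ 2$ for $A_1\tilde A_2\subset F_4$;
- $2\otimes3\otimes3,\ 3\otimes3,\ 2$ for $A_1A_2A_2\subset E_6$;
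- $10\otimes4,\ 5\otimes6,\ 5\otimes4,\ 10,\ 4$ for $A_4A_3\subset E_8$.

The block sizes follow from the Clebsch–Gordan rule. A block of size $b$ in $\mathfrak n_j$ occupies $b$ consecutive heights centred at $j(p+\frac12)$. This gives the following table.

| $G$ | block sizes on $\mathfrak n_1;\dots;\mathfrak n_p$ | $(n_j)$ | $(n'_j)$ |
|---|---|---|---|
| $F_4$ | 6,4,2; 5,1; 2 | 3,2,1 | 4,2,0 |
| $E_6$ | 6,4,4,2,2; 5,3,1; 2 | 5,3,1 | 6,3,0 |
| $E_8$ | 10,8,6,6,4,4,2; 9,7,5,5,3,1; 8,6,4,2; 7,3; 4 | 7,6,4,2,1 | 8,6,4,2,0 |

In each case
$$\sum_jn_j=\sum_jn'_j,\qquad \prod_jj^{n_j}=p\prod_jj^{n'_j}.\tag b$$
The centralizer of $e$ has dimension $\operatorname{rk}G+2\sum_j n_j$. So the orbit $O_e$ of $e$ has dimension $2d$.

**5.2.** We evaluate 5.1(a) at $\check\omega$. The one-parameter group defined by $\check\omega$ fixes $e$, so equivariant classes for it can be computed at $e$. Thus $p_Y(\check\omega)=0$ if $e\notin Y$. If $Y$ is smooth at $e$, then $p_Y(\check\omega)$ is the product of the weights on the normal space.

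Suppose that $e\in Y$. By comparing dimensions, $Y$ is an orbital variety for $O_e$.

Let $\Omega\subset\mathfrak n$ be the open set of elements whose component in $\mathfrak n_0$ is regular in the Levi subalgebra. We claim that $\bar O_e\cap\Omega=B\cdot e$. Every element of $\Omega$ is $B$-conjugate to one which $\check\omega$ contracts to $e$. If such an element lies in $\bar O_e$, it lies in $O_e$. The attracting set of $e$ in the smooth variety $O_e$ is irreducible, of dimension $\dim[\mathfrak n_{>0},e]$. It contains the closed orbit $\exp(\mathfrak n_{>0})\cdot e$, which has the same dimension. The claim follows.

Hence $Y=\overline{B\cdot e}$. This variety is smooth at $e$, with normal space $\mathfrak n_{>0}/[\mathfrak n_{>0},e]$. So $p_Y(\check\omega)=\prod_jj^{n_j}$.

The right side of 5.1(a) takes the nonzero value $\ell^d\prod_jj^{n'_j}$ at $\check\omega$. Therefore this $Y$ does occur, and 5.1(b) gives
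$$r_Y=\ell^d/p.$$
By 4.3(c) we obtain the following modules. The strata are labelled as in [L2, §4].

| $G$ | condition | type of $Z_G(s)$ | stratum | unipotent class $C$ | $\dim C$ | dimension of module |
|---|---|---|---|---|---|---|
| $F_4$ | $3$ divides $\ell$ | $A_2\tilde A_2$ | $6_6$ | $\tilde A_2+A_1$ | 36 | $\ell^{18}/3$ |
| $E_6$ | $3$ divides $\ell$ | $A_2A_2A_2$ | $10_9$ | $2A_2+A_1$ | 54 | $\ell^{27}/3$ |
| $E_8$ | $5$ divides $\ell$ | $A_4A_4$ | $420_{20}$ | $A_4+A_3$ | 200 | $\ell^{100}/5$ |

**5.3.** It remains to treat $E_7$ and $E_8$ with $p=3$. Let $M$ be the standard Levi subgroup of type $E_6$. Let $V'$ be the module of dimension $\ell^{27}/3$ found in 5.2, lying over a unipotent element $u\in M\cap N$.

Choose $z\in Z_M$ such that $z^{-2\ell}$ has centralizer $M$. Let $K_\lambda$ act on $V'$ as $\lambda(z)K_{\bar\lambda}$, where $\bar\lambda$ is the restriction of $\lambda$ to $T\cap[M,M]$. Let the $E_i$ not belonging to $M$ act as zero. Induce to $\mathbf U_\epsilon$, and divide by the central elements $y_\alpha^\ell$ for the positive roots $\alpha$ outside $M$.

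By the PBW theorem, the resulting module has dimension $\ell^{|R^+|-36}\dim V'=\ell^{|R^+|-9}/3$. It lies over $z^{-2\ell}u$, whose class has dimension $2(|R^+|-9)$. This completes the proof of Theorem 0.2.
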